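\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Tor}{\operatorname{Tor}}
\newenvironment{proof}{\par\noindent{\bf Proof:} }{\hfill$\square$\par\medskip}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Def}[Lemma]{Definition}
\newtheorem{Prop}[Lemma]{Proposition}
\newtheorem{Thm}[Lemma]{Theorem}
\newtheorem{Examp}{Example}[section]

\begin{document}
\title{Torsion Orders of Generic Complete Intersections with a Point}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the generic Fano complete intersection of multidegree $(d_1,\ldots,d_c)$ with a rational point has torsion order exactly $d_1!\cdots d_c!$, in every characteristic, unless all its equations are quadrics. The proof degenerates rational equivalences by a torus action. As an application, counts of rational curves through two or more general points of a general complex complete intersection of this type are divisible by $d_1!\cdots d_c!$.
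\end{abstract}

\section{Introduction}

Two points of a projective space lie on a line, and so they are rationally equivalent. On a Fano variety two points are still joined by rational curves, but the curves need not be defined over the same field as the points. One then knows only that some multiple of the difference of the two points is rationally equivalent to zero. The best possible multiple measures how far the variety is from being rational.

\begin{Def}
Let $X$ be a smooth projective variety over a field $L$, with a rational point $P$. Let $\delta$ be the $L(X)$-point of $X$ given by the generic point. The \emph{torsion order} $\Tor(X)$ is the order of $\delta-P$ in $\CH_0(X_{L(X)})$.
\end{Def}

Equivalently, $\Tor(X)$ is the least positive integer that kills all zero-cycle classes of degree zero over all extensions of $L$. It is a stable birational invariant, and it divides the degree of every unirational parametrization of $X$ over $L$ (see \cite{cl}, \cite{schreieder}).

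Fix a field $k$ and integers $d_1\geq\cdots\geq d_c\geq2$ and $N\geq\sum d_j$. Let $K$ be the field obtained by adjoining to $k$ the coefficients of $c$ forms of these degrees, as indeterminates. The forms define the \emph{generic complete intersection} $X\subset\p^N_K$. Its base change to $L=K(X)$ is the \emph{generic complete intersection with a point}.

Refining an argument of Roitman \cite{roitman}, Chatzistamatiou and Levine \cite{cl} bounded the torsion order from above by $\prod d_j!$. They also found lower bounds in the generic case, with and without a point. Without a point, a factor $\prod d_j$ is already forced by the degrees of the closed points of $X$. With a point this reason disappears, and their result is
$$\prod_j\frac{\operatorname{lcm}(1,\ldots,d_j)}{d_j}\quad\Big|\quad\Tor(X_L)\quad\Big|\quad\prod_jd_j!.$$
For a sextic hypersurface the two bounds are $10$ and $720$. Further factors come from the study of very general hypersurfaces, since the torsion order over $\overline L$ divides $\Tor(X_L)$. The results of \cite{cl}, \cite{schreieder} and \cite{ls} give divisibility by various integers $m\leq d$ in restricted dimensions. The recent papers \cite{hotchkiss}, \cite{bbpz} and \cite{lx} show that the torsion order is nontrivial in all dimensions when $d\geq4$. These results leave a large gap below $d!$. Our main result closes it for $X_L$.

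\vspace{0.1in}\noindent
{\bf Theorem \ref{main}} \emph{If $d_1\geq3$, then $\Tor(X_L)=d_1!\cdots d_c!$.}

\vspace{0.1in}
Thus Roitman's bound cannot be improved even for complete intersections that have a rational point, and any unirational parametrization of $X_L$ has degree divisible by $\prod d_j!$. Intersections of quadrics are a true exception. For them we find the exact value in large dimension, and in small dimension only up to a factor of two.

\vspace{0.1in}\noindent
{\bf Theorem \ref{quadrics}} \emph{If all $d_j=2$, then $\Tor(X_L)$ is $2^{c-1}$ or $2^c$. It is $2^{c-1}$ when $N\geq3c-1$.}

\vspace{0.1in}\noindent
Although $L$ is not algebraically closed, the main theorem has a consequence for complex varieties.

\vspace{0.1in}\noindent
{\bf Theorem \ref{curves}} \emph{Consider a general complex Fano complete intersection with $d_1\geq3$, and the integral rational curves of a given degree on it that pass through $m\geq2$ general points and meet some general linear subspaces of given dimensions. If their number is finite, it is divisible by $d_1!\cdots d_c!$.}

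\vspace{0.1in}
The proof of Theorem \ref{main} goes as follows. We put one point at the origin of an affine chart and the other at infinity. A relation between them gives subvarieties of the universal family that are contracted by the projection to the parameter space. We degenerate these to torus invariant subvarieties, and read off the coefficient of the relation from their multidegrees. Given a prime $p$, we then specialize to polynomials in which all variables but one occur through their $p$-th powers. Each of these variables that survives on the subvariety contributes a factor $p$. At least $\sum\lfloor d_j/p\rfloor$ of them must survive, for otherwise a certain Calabi-Yau variety would have too few zero-cycles. Repeating the process reproduces Legendre's formula for the power of $p$ in $\prod d_j!$. The one variable that is left alone points toward the second point, and this is what prevents that point from lowering the order.

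Section 2 recalls the facts on multidegrees and zero-cycles that we use. Section 3 introduces the spaces of polynomials and translates the problem into one on multidegrees. Section 4 carries out the degeneration, and Section 5 proves the vanishing result that counts the surviving variables. Section 6 contains the proofs of the theorems above, and examples.

Working with zero-cycles on an affine open set follows the relative torsion orders of Lange and Schreieder \cite{ls}. The degeneration in Lemma \ref{invariant} and the recursion in Lemma \ref{cut} are the usual ones from the theory of multidegrees (cf.\ \cite{ms}, Ch.~8).

\section{Brief review of multidegrees and zero-cycles}

In Sections 2--5 the field $k$ is algebraically closed, and subvarieties are closed and integral. We refer to \cite{fulton} for Chow groups, and to \cite{eg} and \cite{brion} for their equivariant version, which has the same localization, homotopy invariance and Gysin maps.

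Let $T$ be a torus, and $w_0,\ldots,w_r$ a basis of its character lattice.

\begin{Prop}\label{facts}
\emph{(\cite{eg}; \cite{brion}, \S2)}
\begin{enumerate}
\item For a representation $W$ of $T$ we have $\CH_T^*(W)=\Z[w_0,\ldots,w_r]$. Pullback along an equivariant morphism between representations is the identity of this ring. The class of a subrepresentation $W'$ is the product of the weights of $W/W'$.
\item For a quasi-projective scheme $Y$ with a linearized action of $T$,
$$\CH_i(Y)=\CH^T_i(Y)\Big/\sum_aw_a\CH^T_{i+1}(Y).$$
\end{enumerate}
\end{Prop}

The class $[\Gamma]_W$ of an invariant subvariety $\Gamma\subset W$ is its \emph{multidegree}. It is a homogeneous polynomial of degree $\operatorname{codim}\Gamma$. If $T$ acts through another torus $T'$, the multidegree for $T$ is obtained from the one for $T'$ by pulling back characters.

The next statement is a form of the argument of Bloch and Srinivas \cite{bs}, with slopes used in positive characteristic as in Esnault \cite{esnault}.

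\begin{Prop}\label{bs}
Let $Y$ be a smooth connected projective variety of dimension $m\geq1$ over an algebraically closed field $E$. Suppose that $H^m(Y,\cO)\neq0$ and $H^i(Y,\cO)=0$ for $0<i<m$. In characteristic $\ell>0$, suppose also that Frobenius is bijective on $H^m(Y,\cO)$. Then for every dense open $U\subset Y$, the generic point has infinite order in $\CH_0(U_{E(Y)})$.
\end{Prop}

\begin{proof}
Otherwise, by localization and spreading out, a nonzero multiple of the diagonal is rationally equivalent to a combination of subvarieties $Z\subset Y\times Y$, each of which fails to dominate one of the factors. Let $D$ be a smooth projective alteration \cite{dejong} of the image of $Z$ in that factor, and write $\dim D=m-a$ with $a\geq1$. Some smooth projective alteration of $Z$ maps to $D$. Hence the action of $Z$ on $H^m(Y)$, with rational coefficients, factors through $H^m(D)$ or through $H^{m-2a}(D)(-a)$.

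In characteristic zero we may assume $E=\C$. Neither group has a part of Hodge type $(0,m)$, so the diagonal acts as zero on $H^{0,m}(Y)$. This is a contradiction.

In characteristic $\ell$ we use crystalline cohomology. Both groups have all slopes $\geq1$. The part of $H^m(Y)$ of slope $<1$ is $H^m(Y,W\cO)\otimes\Q$ (\cite{illusie}, II.3), so it is enough to see that this is nonzero. The map $H^{m-1}(W\cO)\to H^{m-1}(\cO)$ is onto. Therefore the Verschiebung $V$ is injective on $H^m(W\cO)$, with cokernel $H^m(\cO)$. The Frobenius $F$ commutes with $V$ and is bijective on the cokernel, so it is bijective on the $V$-complete module $H^m(W\cO)$. Thus $\ell=FV$ is injective on this nonzero module.
\end{proof}

\section{Contracted subvarieties}

Fix $d_1\geq\cdots\geq d_c\geq2$. For integers $1\leq q\leq d_1$ and $r\geq0$, let $c_q$ be the number of $j$ with $d_j\geq q$, and let $V=\A^{1+r}$ have coordinates $x,y_1,\ldots,y_r$. For $j\leq c_q$ we take the lattice points of a simplex, with two vertices removed:
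$$A_j=\{(a,\beta)\in\Z_{\geq0}\times\Z_{\geq0}^r~|~a+q|\beta|\leq d_j\}\setminus\{(0,0),(d_j,0)\}.$$
Let $B=B(q,r)$ be the vector space of tuples $F=(F_1,\ldots,F_{c_q})$, where $F_j$ is a combination of the monomials $x^ay^\beta$ with $(a,\beta)\in A_j$. Note that $x,y_1,\ldots,y_r$ are allowed in every $F_j$. Put $b=\dim B$ and
$$\cU=\cU(q,r)=\{(z,F)\in V\times B~|~F(z)=0\}.$$
We write $U$ for the generic fiber of $\cU\to B$. It contains the origin $O$. When $q=1$, it is an affine chart of the generic complete intersection through the origin and the point at infinity of the $x$-axis.

The torus $T=\G_m^{1+r}$ acts on $V$ with weights $w_0,\ldots,w_r$, and on $B$ by $(tF)(z)=F(t^{-1}z)$. It preserves $\cU$. Let $\omega=w_0\cdots w_r$, which is the multidegree of $O\times B$.

At every point $z\neq O$, evaluation $B\to k^{c_q}$ is onto. So
$$\cU^\circ=\cU\setminus(O\times B)$$
is a subbundle of $(V\setminus O)\times B$ over $V\setminus O$, whose quotient is equivariantly trivial of rank $c_q\geq1$.

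\begin{Lemma}\label{omega}
The image of $\CH^T_*(\cU)\to\CH^T_*(V\times B)$ consists of multiples of $\omega$. In particular it is zero in dimensions greater than $b$.
\end{Lemma}

\begin{proof}
By homotopy invariance, every class on $\cU^\circ$ is the restriction of a class $\gamma$ on $(V\setminus O)\times B$. Its pushforward is $\gamma$ times the top Chern class of the quotient bundle, which is zero. Hence a class coming from $\cU$ vanishes on $(V\setminus O)\times B$, and so it comes from $O\times B$.
\end{proof}

For $\gamma\in\CH_b^T(\cU)$ we may thus write the pushforward as $e(\gamma)\omega$ with $e(\gamma)\in\Z$. By Lemma \ref{omega} and Proposition \ref{facts}(2), this descends to a homomorphism
$$e:\CH_b(\cU)\longrightarrow\Z,\qquad e(O\times B)=1.$$

\begin{Def}
A subvariety $\Gamma\subset V\times B$ is \emph{contracted} if its image in $B$ has smaller dimension than $\Gamma$. Let $I(q,r)\subset\Z$ be the subgroup generated by the numbers $e(\Gamma)$, for all contracted $\Gamma\subset\cU(q,r)$ of dimension $b$.
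\end{Def}

\begin{Lemma}\label{order}
If $aO=0$ in $\CH_0(U)$, then $a\in I(q,r)$. The converse holds when $1+r>c_q$.
\end{Lemma}

\begin{proof}
A subvariety of dimension $b$ is contracted exactly when it does not dominate $B$. So $\CH_0(U)$ is the quotient of $\CH_b(\cU)$ by the classes of contracted subvarieties, which gives the first statement. If $1+r>c_q$, then $\CH_b(\cU^\circ)=\CH_{c_q}(V\setminus O)=0$. Hence $O\times B$ generates $\CH_b(\cU)$, and $e$ is an isomorphism.
\end{proof}

\section{Toric degeneration of contracted subvarieties}

The goal of this section is Theorem \ref{step}, which compares the groups $I(q,r)$ for different $q$. We first check that two standard operations preserve contractedness.

\begin{Lemma}\label{invariant}
The group $I(q,r)$ is generated by the $e(\Gamma)$ with $\Gamma$ contracted of dimension $b$ and $T$-invariant.
\end{Lemma}

\begin{proof}
Let $\Gamma$ be contracted of dimension $b$, let $D$ be the closure of its image in $B$, and let $\lambda:\G_m\to T$ be a one-parameter subgroup. Take the closures
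$$\mathcal G=\overline{\{(\lambda(t)\gamma,t)~|~\gamma\in\Gamma\}}\subset\cU\times\A^1,\qquad
\mathcal D=\overline{\{(\lambda(t)F,t)~|~F\in D\}}\subset B\times\A^1.$$
The fiber $\mathcal G_0$, which may be empty, is rationally equivalent to $\Gamma$ in $\cU$. It lies over $\mathcal D_0$, whose dimension is at most $\dim D<b$. So its components are contracted. They are invariant under $\lambda$, and under every subtorus that preserves $\Gamma$. Now apply this successively to a basis of one-parameter subgroups.
\end{proof}

By a \emph{coordinate subspace} of $B$ we mean one defined by the vanishing of some of the coefficients of the $F_j$.

\begin{Lemma}\label{cut}
Let $B_1\subset B$ be a coordinate subspace, $u$ a coordinate on it, and $B_2=\{u=0\}\subset B_1$. If $\Gamma\subset V\times B_1$ is invariant and contracted, then
$$[\Gamma]_{V\times B_1}=\sum_ig_i\,[\Gamma_i]_{V\times B_2},$$
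where the $\Gamma_i\subset\Gamma\cap(V\times B_2)$ are invariant and contracted, the $g_i\in\Z[w_0,\ldots,w_r]$ are homogeneous, and all terms have the same degree.
\end{Lemma}

\begin{proof}
We compute the pullback of $[\Gamma]$ to $V\times B_2$. If $u$ vanishes on $\Gamma$, it is $[\Gamma]_{V\times B_2}$ times the weight of $B_1/B_2$. Otherwise it is the class of the divisor of $u$ on $\Gamma$. Each component $\Gamma_i$ of this divisor is invariant. By the theorem on fiber dimensions, every closed point of $\Gamma$ lies on an irreducible curve in $\Gamma$ that maps to a point of $B$. For a general point of $\Gamma_i$ this curve lies in $\{u=0\}$, hence in $\Gamma_i$. So $\Gamma_i$ is contracted.
\end{proof}

\begin{Thm}\label{step}
Let $p$ be a prime with $pq\leq d_1$. Then
$$I(q,r)\subset\sum_{s=0}^rp^s\,I(pq,s).$$
\end{Thm}

\begin{proof}
For $S\subset\{1,\ldots,r\}$, let $V_S\subset V$ be defined by $y_a=0$ for $a\notin S$. Let $B_S\subset B$ consist of the tuples
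$$F_j=G_j\big(x,(y_a^p)_{a\in S}\big)\quad(j\leq c_{pq}),\qquad F_j=0\quad(j>c_{pq}),$$
with $G\in B(pq,|S|)$. It is a coordinate subspace, and $B_{S'}\subset B_S$ for $S'\subset S$. For a subvariety $\Gamma$, let $S(\Gamma)$ be the set of $a$ such that $y_a$ does not vanish identically on $\Gamma$.

Let $\Gamma\subset\cU$ be invariant and contracted of dimension $b$. Consider homogeneous expressions
\begin{equation}\label{expr}
e(\Gamma)\,\omega=\sum_ig_i\,[\Gamma_i]_{V\times B_i},
\end{equation}
in which $\Gamma_i\subset\cU\cap(V\times B_i)$ is invariant and contracted, and $B_i$ is a coordinate subspace containing $B_{S(\Gamma_i)}$. The pair $(\Gamma,B)$ gives one. Whenever $B_i\neq B_{S(\Gamma_i)}$, we apply Lemma \ref{cut} with a coordinate that vanishes on $B_{S(\Gamma_i)}$. The new subvarieties lie in $\Gamma_i$, so their sets $S$ can only be smaller, and we get another expression of the same kind. The dimension of $B_i$ drops each time. In the end we have (\ref{expr}) with $B_i=B_{S(\Gamma_i)}$ for all $i$.

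Fix a term, and write $S=S(\Gamma_i)$ and $s=|S|$. Then $\Gamma_i\subset V_S\times B_S$. Consider the finite flat map
$$\pi:V_S\times B_S\longrightarrow\A^{1+s}\times B(pq,s),\qquad\big(x,(y_a),F\big)\mapsto\big(x,(y_a^p),G\big).$$
It is equivariant for the surjection of tori $t\mapsto(t_0,(t_a^p)_{a\in S})$. So $\Gamma'=\pi(\Gamma_i)$ is an invariant contracted subvariety of $\cU(pq,s)$.

We claim that the flat pullback of $\Gamma'$ is the cycle $\Gamma_i$, with multiplicity one. Every component of $\pi^{-1}(\Gamma')$ dominates $\Gamma'$, and so it meets the open set where $y_a\neq0$ for all $a\in S$. On this set, $\pi$ is a torsor under the subgroup scheme $\mu_p^S\subset T$, which acts trivially on $x$ and on $B_S$. The subscheme $\Gamma_i$ is invariant under this subgroup, so there it equals the preimage of its image. This proves the claim, also in characteristic $p$.

Let $f(w_0,w'_1,\ldots,w'_s)$ be the multidegree of $\Gamma'$. By the claim, our term of (\ref{expr}) is
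$$g_i\cdot\prod_{a\in\{1,\ldots,r\}\setminus S}w_a\cdot f\big(w_0,(pw_a)_{a\in S}\big).$$
Its degree is $1+r$, so $\Gamma'$ has codimension at most $1+s$. If the codimension is smaller, then $f=0$ by Lemma \ref{omega}. If it is $1+s$, then $g_i$ is an integer and the term equals $g_i\,p^se(\Gamma')\,\omega$, with $e(\Gamma')\in I(pq,s)$. The theorem now follows from Lemma \ref{invariant}.
\end{proof}

\section{A vanishing theorem}

Theorem \ref{step} is useful because its terms with small $s$ are zero. We begin with the Calabi-Yau varieties responsible for this.

\begin{Lemma}\label{cy}
Suppose that $d_j=2k_j$ for all $j$, and that $s=\sum k_j-1$ is at least $c$. Then $I(2,s)=0$.
\end{Lemma}

\begin{proof}
Let $B=B(2,s)$. By Lemma \ref{order} we have to show that $O$ has infinite order in $\CH_0(U)$.

Let $B^+$ be obtained from $B$ by allowing constant terms, let $\cU^+\subset V\times B^+$ be the universal zero locus, and let $U^+$ be its fiber over $E=k(B^+)$. This fiber is not empty, since $\cU^+\to B^+$ is smooth over the tuple $(y_1,\ldots,y_c)$. The space $B^+$ is stable under translations of $V$, and $(z,G)\mapsto(z,G(z+\cdot\,))$ is an isomorphism $\cU^+\to V\times B$. It identifies $U^+_{E(U^+)}$, together with the generic point, with a base change of $(U,O)$. So it is enough to find a compactification of $U^+_{\overline E}$ to which Proposition \ref{bs} applies.

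Let $Q=\{z_0z_2=z_1^2\}\subset\p^{s+2}$, with coordinates $z_0,z_1,z_2,y_1,\ldots,y_s$, and let $\Lambda=\{z_0=z_1=z_2=0\}$ be its vertex. The chart $z_0=1$ of $Q$ is $V$, with $x=z_1$. Forms of degree $k_j$ restrict to the span of the $x^ay^\beta$ with $a+2|\beta|\leq2k_j$. The coefficient of $x^{2k_j}$ is the value at $O'=(0:0:1:0:\cdots:0)$. Thus $B^+$ is the space of tuples in $\bigoplus_jH^0(Q,\cO(k_j))$ that vanish at $O'$.

A general tuple $G$, with no condition at $O'$, cuts out a complete intersection $Y$ of type $(2,k_1,\ldots,k_c)$ in $\p^{s+2}$, of dimension $m=s+1-c\geq1$. The degrees add up to $s+3$. So $H^0(Y,\cO)$ and $H^m(Y,\cO)$ are one-dimensional, and the groups in between vanish. Moreover:
\begin{enumerate}
\item The equations $G$ cut both $Q\setminus\Lambda$ and $\Lambda$ transversally.
\item In characteristic $\ell>0$, Frobenius is nonzero on $H^m(Y,\cO)$.
\end{enumerate}
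The first property is Bertini's theorem. For the second, put $f=(z_0z_2-z_1^2)G_1\cdots G_c$. The Koszul complex identifies $H^m(Y,\cO)$ with $H^{s+2}(\p^{s+2},\cO(-s-3))$, and Frobenius with $\xi\mapsto f^{\ell-1}\xi^\ell$. So we need the coefficient of $(z_0z_1z_2y_1\cdots y_s)^{\ell-1}$ in $f^{\ell-1}$ to be nonzero. This coefficient is a polynomial in $G$, and it equals $1$ when the $G_j$ are monomials with product $z_1y_1\cdots y_s$.

These properties define an open set of tuples that is stable under the projective automorphisms of $Q$. Those act transitively on $Q\setminus\Lambda$, so we can move a point of $Y\setminus\Lambda$ to $O'$. Hence the open set meets $B^+$, and contains its generic point. From now on let $Y$ be the corresponding variety over $\overline E$.

Let $\rho:\widetilde Q\to Q$ be the blow-up of $\Lambda$. It is smooth, its exceptional divisor is $\p^1\times\Lambda$, and $R\rho_*\cO=\cO$. By the first property, the equations $G$ cut both this divisor and its complement transversally. So $\widetilde Y=\rho^{-1}(Y)$ is smooth of dimension $m$. The Koszul complex and the projection formula show that $\rho^*:H^i(Y,\cO)\to H^i(\widetilde Y,\cO)$ is an isomorphism for all $i$. Thus $\widetilde Y$ satisfies the hypotheses of Proposition \ref{bs}, and it contains $U^+_{\overline E}$ as a dense open set.
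\end{proof}

We return to an arbitrary multidegree, and put $\kappa(q)=\sum_j\lfloor d_j/q\rfloor$.

\begin{Thm}\label{vanish}
Let $2\leq q\leq d_1$. If $d_1\geq3$, then $I(q,s)=0$ for $s<\kappa(q)$. If $d_1=2$, then $I(2,s)=0$ for $s<c-1$.
\end{Thm}

\begin{proof}
A contracted subvariety cannot lie in $O\times B$. So it lies in the closure of $\cU^\circ$, which is irreducible of dimension $b+1+s-c_q$. For $s<c_q-1$ there is therefore none of dimension $b$. This proves the second statement.

Let $d_1\geq3$. We have $I(q,s)\subset I(q,s+1)$. Indeed, an invariant contracted $\Gamma$ for $(q,s)$ gives the invariant contracted subvariety
$$\{((z,0),F)~|~(z,F|_{y_{s+1}=0})\in\Gamma\}\subset\cU(q,s+1),$$
whose multidegree is $w_{s+1}[\Gamma]$. So we may assume $s=\kappa(q)-1$. Put $k_j=\lfloor d_j/q\rfloor$ for $j\leq c_q$.

First suppose that all $k_j=1$. Then $s=c_q-1$, and the only candidate for $\Gamma$ is the closure of $\cU^\circ$. Since $d_1\geq3$, the tuple $F=(x^2-x,y_1,\ldots,y_s)$ belongs to $B$. It has a simple zero at $(1,0,\ldots,0)$, where $\cU^\circ\to B$ is therefore \'etale. So the closure of $\cU^\circ$ is not contracted, and $I(q,s)=0$.

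Now suppose that some $k_j\geq2$, so that $s\geq c_q$. Let $B'$ be the space $B(2,s)$ formed for the multidegree $(2k_1,\ldots,2k_{c_q})$. It is a coordinate subspace of $B(q,s)$, because $a+2|\beta|\leq2k_j$ implies $a+q|\beta|\leq qk_j\leq d_j$, and the pure powers $x^a$ in $B'$ have $a<2k_j\leq d_j$. Let $\Gamma$ be invariant and contracted of dimension $b$. Repeated use of Lemma \ref{cut} gives
$$e(\Gamma)\,\omega=\sum_ig_i\,[\Gamma_i]_{V\times B'},$$
where the $\Gamma_i$ are invariant contracted subvarieties of the universal zero locus over $B'$, of dimension at least $\dim B'$. Those of larger dimension have multidegree zero by Lemma \ref{omega}. The others have multidegree zero by Lemma \ref{cy}. Hence $e(\Gamma)=0$.
\end{proof}

\section{Torsion orders and rational curves}

\subsection{The generic complete intersection with a point}

Let $k$ be any field, and let $X$, $K$ and $L$ be as in the introduction. Put $M=K(X\times X)$, and let $P_1,P_2\in X(M)$ be the two tautological points. Then $\Tor(X_L)$ is the order of $P_1-P_2$ in $\CH_0(X_M)$. We use the upper bound of \cite{cl}, Proposition 5.2, in the following form: on a smooth complete intersection in $\p^N$ with $\sum d_j\leq N$, the number $\prod d_j!$ kills all zero-cycle classes of degree zero, over every extension field.

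\begin{Thm}\label{main}
If $d_1\geq3$, then $\Tor(X_L)=d_1!\cdots d_c!$.
\end{Thm}

\begin{proof}
Only the lower bound remains. The order can only drop when $k$ is enlarged, so we may assume that $k$ is algebraically closed.

Choose coordinates, over the field generated by the coordinates of $P_1$ and $P_2$, in which $P_1$ is the origin $O$ of $\A^N$ and $P_2$ is the point at infinity of the $x$-axis. This identifies $M$ with a purely transcendental extension of $k(B(1,N-1))$, and the affine part of $X_M$ with the base change of $U$. Such an extension does not change $\CH_0$. Restricting the relation $\Tor(X_L)(P_1-P_2)=0$ to the affine part, we get $\Tor(X_L)\,O=0$ in $\CH_0(U)$. By Lemma \ref{order},
\begin{equation}\label{member}
\Tor(X_L)\in I(1,N-1).
\end{equation}

Fix a prime $p$, and put $\nu_i=\sum_{l>i}\kappa(p^l)$. We show by descending induction on $i$ that $I(p^i,r)\subset p^{\nu_i}\Z$ for all $r$, whenever $p^i\leq d_1$. If $p^{i+1}>d_1$, then $\nu_i=0$. Otherwise Theorems \ref{step} and \ref{vanish} give
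$$I(p^i,r)\subset\sum_{s\geq\kappa(p^{i+1})}p^sI(p^{i+1},s)\subset p^{\kappa(p^{i+1})+\nu_{i+1}}\Z=p^{\nu_i}\Z.$$
By Legendre's formula, $\nu_0=\sum_j\sum_{l\geq1}\lfloor d_j/p^l\rfloor$ is the exponent of $p$ in $\prod d_j!$. Together with (\ref{member}), this proves the theorem.
\end{proof}

\subsection{Intersections of quadrics}

\begin{Thm}\label{quadrics}
If all $d_j=2$, then $\Tor(X_L)$ is $2^{c-1}$ or $2^c$. It is $2^{c-1}$ when $N\geq3c-1$.
\end{Thm}

\begin{proof}
For the lower bound we may again assume $k$ algebraically closed, and (\ref{member}) still holds. Theorems \ref{step} and \ref{vanish} give $I(1,N-1)\subset2^{c-1}\Z$. The general upper bound is $2^c$.

Let $N\geq3c-1$. The line $P_1P_2$ is not contained in $X$. Over $M$ we can choose the equations so that $Q_2,\ldots,Q_c$ vanish on it and $Q_1$ does not. The planes through the line form a $\p^{N-2}$. Those on which $Q_2,\ldots,Q_c$ vanish are defined by $2(c-1)$ linear and $c-1$ quadratic equations. Since $N-2\geq3(c-1)$, this scheme carries a zero-cycle of degree $2^{c-1}$.

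Take one of its closed points, with residue field $M'$. The corresponding plane meets $X$ in a conic, which the line $P_1P_2$ cuts transversally at $P_1$ and $P_2$. The conic is either smooth or a union of two lines defined over $M'$. In both cases $P_1=P_2$ in $\CH_0(X_{M'})$, so $[M':M]$ kills $P_1-P_2$ over $M$. Hence so does $2^{c-1}$.
\end{proof}

\subsection{Counting rational curves}

\begin{Thm}\label{curves}
Consider a general complex Fano complete intersection with $d_1\geq3$, and the integral rational curves of a given degree on it that pass through $m\geq2$ general points and meet some general linear subspaces of given dimensions. If their number is finite, it is divisible by $d_1!\cdots d_c!$.
\end{Thm}

\begin{proof}
Let $S$ be the irreducible variety that parametrizes the equations, the points $P_1,\ldots,P_m$ and the linear subspaces, and let $E=\C(S)$. Then $E$ is the function field over $M$ of the product of $X^{m-2}$ with some Grassmannians. This product is smooth and has an $M$-point. By specialization, $\CH_0(X_M)\to\CH_0(X_E)$ is injective. So $P_1-P_2$ has order $\prod d_j!$ over $E$, by Theorem \ref{main}.

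The number in the theorem is the number of such curves over $\overline E$. Each of them, say $C$, is smooth at $P_1$. Indeed, otherwise $P_1$ is algebraic over the field generated by $C$ and the remaining data, and this field has transcendence degree $\dim S$. Replace $P_1$ by a generic point of $C$. The new data specialize to the old ones, so they still form a generic point of $S$. Together with $C$ they generate a field of transcendence degree $\dim S+1$, which contradicts the finiteness of the set of curves. In the same way $C$ is smooth at $P_2$.

Let $E'$ be the field of definition of $C$ over $E$. The normalization of $C$ is then $\p^1_{E'}$, and $P_1,P_2$ lift to rational points of it. So $[E':E]$ kills $P_1-P_2$ over $E$. Thus the size of every Galois orbit of curves is divisible by $\prod d_j!$.
\end{proof}

\begin{Examp}{\rm
Through two general points of a general cubic surface there pass $72$ twisted cubics and $12$ nodal plane cubics. Both numbers are multiples of $3!$, as the last step of the proof predicts.
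}\end{Examp}

\begin{Examp}{\rm
In dimension $2\sum(d_j-1)-1\geq3$, Beauville \cite{beauville} found that the number of conics through two general points is
$$\tfrac12\prod_jd_j!\cdot\prod_j(d_j-1)!.$$
This is a multiple of $\prod d_j!$ exactly when $d_1\geq3$. For quadrics it is $2^{c-1}$, so the hypothesis $d_1\geq3$ is needed in Theorem \ref{curves}, just as in Theorem \ref{main}.
}\end{Examp}

\end{document}
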